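\documentclass[12pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{assumption}[thm]{Assumption}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\dif}{{\rm d}}
\newcommand{\re}{{\rm e}}
\newcommand{\La}{\Lambda}
\newcommand{\Up}{\Upsilon}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!| #1|\!|\!|}

\begin{document}
\title[Navier--Stokes equations forced by degenerate stable noises]{Exponential mixing of 2D and 3D Navier--Stokes equations forced by degenerate stable noises, at a rate polynomial in the viscosity}
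\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Navier--Stokes equations in a periodic box with one longest side. They are driven by an analytic body force and by independent symmetric $\alpha$-stable noises ($0<\alpha<2$) on a fixed finite set of Fourier modes; twelve modes suffice in 3D and four in 2D. We prove exponential mixing in total variation at every viscosity $\nu$, with a rate that is bounded below by a \emph{power} of $\nu$ as $\nu\to0$. In 3D this holds for every Markov chain of Leray solutions. The proof is by coupling. Large jumps make the flow laminar for a while, and during that time the small jumps are adjusted so that two solutions meet exactly.
\end{abstract}
\maketitle

\section{Introduction}
This paper is about the speed at which the degenerate stochastic Navier--Stokes system
\begin{equation}\label{e:NS}
\begin{cases}
\dif u=[\nu\Delta u-u\cdot\nabla u-\nabla\pi+f]\,\dif t+\sum_{j=1}^d b_je_j\,\dif L_j(t),\\
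{\rm div}\,u=0
\end{cases}
\end{equation}
forgets its initial state. The domain is a periodic box of dimension two or three, $f$ is a deterministic force, $e_1,\dots,e_d$ are Fourier modes, and $L_1,\dots,L_d$ are independent symmetric $\alpha$-stable processes. The forced modes do not depend on the viscosity $\nu$.

Xu \cite{Xu} proved exponential mixing for a system of two SDEs with one L\'evy noise, when the unforced direction is strongly dissipative. He asked for an extension to SPDEs with finitely many independent jump noises, and explained the obstacle: such noises never jump together. Sun, Xie and Xu \cite{SXX} treated bounded Lipschitz nonlinearities with noises that jump simultaneously in sufficiently many modes. Peng, Zhai and Zhang \cite{PZZ} proved uniqueness of the invariant measure for the 2D Navier--Stokes equations with a four-dimensional jump noise having exponential moments. For Gaussian or bounded degenerate noises, exponential mixing in 2D is known in Wasserstein-type distances; see \cite{HM06,HM08,KNS} and, for localized noises, \cite{LXZ,Zhao}. In 3D, ergodicity of Markov solutions has been proved when Gaussian noise acts on all modes \cite{DD,FR,Od} or on all but finitely many \cite{RX,ADX}. Markov selections with jumps were constructed in \cite{DZ}.

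For turbulence, one also needs to know how the mixing rate depends on $\nu$ \cite{Kup}. The usual proofs wait until the noise has been small for so long that the fluid nearly comes to rest. The resulting bounds are exponentially small in $1/\nu$, even for non-degenerate noise. Bedrossian and Liss \cite{BL} obtained the optimal polynomial rate for each fixed Galerkin truncation with Gaussian noise, and described the infinite-dimensional problem as out of reach.

Our main result is such a bound for the full equations with stable noise. For fixed $b_j>0$, fixed analytic $f$ and all $\nu\le1/2$, it gives
\begin{equation}\label{e:Intro}
\|{\rm Law}(u(t))-\mu\|_{\rm TV}\le C\big(1+\|u(0)/\nu\|_{L^2}^{\alpha/10}\big)\exp(-\nu^{C}t),\qquad t\in\nu^{-1}\mathbb N,
\end{equation}
where $\mu$ is the unique invariant measure and $C$ does not depend on $\nu$. So the mixing time is polynomial in the Reynolds number. As far as we know, no bound of this kind was available for the untruncated equations with additive noise. Even for a fixed $\nu$, the result goes beyond the works above: it covers the 3D equations with finitely many forced modes, the distance is total variation, and the noises are independent with any $\alpha\in(0,2)$.

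As in \cite{Xu}, we use a coupling that starts from large jumps. Here their role is to create a strong helical shear flow. Heavy tails make this only polynomially unlikely. The shear suppresses the instabilities until viscosity has removed it, and meanwhile we use the small jumps to cancel more and more frequencies of the difference of two solutions. Several ingredients come from earlier work. The alternation of control and dissipation is the scheme of Lebeau and Robbiano \cite{LR}. The cone estimate for the Malliavin matrix and the change of variables in the noise follow \cite{HM06} and \cite{KNS}. Conditioning on the subordinator is taken from \cite{Zh,PZZ}, and the bracket computation from \cite{Ro}. The determinant argument in Lemma \ref{l:Cone} is familiar from linear bandits \cite{APS}. The commutator in Lemma \ref{l:Lin} is a truncated form of the one in \cite{BW,WZ}, and the stability of the helical flow under small perturbations was studied in \cite{SW}. The two new estimates are a subquadratic bound on the logarithm of the cost of controlling frequencies up to $N$ (Theorem \ref{t:Cou}), and the stability of a strong helical flow under large rough forcing (Theorem \ref{t:Lam}).

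The method has limits. It needs a box with one longest side, which may be arbitrarily close to a cube but not equal to one. It says nothing about Gaussian noise. The exponent $C$ in \eqref{e:Intro} is large, and we have not tried to optimize it. In 3D we do not show that different Markov chains of Leray solutions have the same invariant measure.

Section 2 contains the notation, the main theorem and some basic estimates. One step of the coupling is constructed in Section 3. Section 4 studies solutions near a strong helical flow. The main theorem is proved in Section 5.

\section{Notations and main results}
The box is $(\R/\ell_1\Z)\times(\R/\ell_2\Z)\times(\R/2\pi\Z)$. Its wave vectors form the lattice generated by
$$k^1=(2\pi/\ell_1,0,0),\qquad k^2=(0,2\pi/\ell_2,0),\qquad k^3=(0,0,1).$$
The subscript $h$ refers to the first two (horizontal) coordinates. Let $H$ be the space of divergence-free $L^2$ fields with zero mean, with norm $\|\cdot\|$. In the \emph{2D case}, $H$ contains only the fields with $u_2=0$ that do not depend on $x_2$, and $k^2$ is omitted. We write
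$$\|u\|_s=\||\nabla|^su\|,\qquad [u]_\La=\|\re^{|\nabla|/\La}u\|_5 .$$
Let $\Pi_N$ be the projection onto the frequencies $|k|\le N$, and let $B(u,v)$ be the Leray projection of $u\cdot\nabla v$. A \emph{plane wave} with wave vector $k$ is a field $e=a\cos(k\cdot x)+a'\sin(k\cdot x)$ in $H$. It satisfies $B(e,e)=0$.

The substitution $u(t)=\nu\tilde u(\nu t)$ replaces $(\nu,f,b_j)$ by $(1,\nu^{-2}f,\nu^{-1-1/\alpha}b_j)$. From now on we therefore study
\begin{equation}\label{e:Eq}
\dif u=[\Delta u-B(u,u)+f]\,\dif t+\dif Z,\qquad Z(t)=\sum_{j=1}^db_jL_j(t)e_j .
\end{equation}

\subsection{The noise and the assumptions}
\begin{assumption}\label{a:}
We suppose the following.
\begin{itemize}
\item[(A1)] $\ell_1,\ell_2<2\pi$.
\item[(A2)] $e_1,\dots,e_d$ are orthonormal plane waves. Their span contains all plane waves with wave vectors $k^1,k^2,k^3$.
\item[(A3)] $L_1,\dots,L_d$ are independent L\'evy processes with $\E\re^{{\rm i}yL_j(t)}=\re^{-t|y|^\alpha}$, where $0<\alpha<2$.
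\item[(A4)] $f\in H$, and $\rho\ge2$ is a number such that $[f]_\rho\le\rho$ and $\rho^{-1}\le b_j\le\rho$ for all $j$.
\end{itemize}
\end{assumption}

\begin{rem}
(A2) allows $d=12$ in 3D and $d=4$ in 2D. Every real analytic $f$ satisfies (A4) for some $\rho$, and (A4) remains true when $\rho$ is increased. \emph{Throughout the proofs, constants $c,C$ depend only on $\alpha$, the box and $e_1,\dots,e_d$.}
\end{rem}

We use the following standard facts (see \cite{Ber}). By subordination,
\begin{equation}\label{e:Sub}
L_j(t)=\sum_{s\le t}\big(S_j(s)-S_j(s-)\big)^{1/2}g_{j,s}.
\end{equation}
Here the $S_j$ are independent $\alpha/2$-stable subordinators. Given these, the \emph{marks} $g_{j,s}$ are independent standard Gaussian variables. Jumps of $S_j$ of size at least $y$ arrive at rate $cy^{-\alpha/2}$. Moreover,
\begin{equation}\label{e:Tail}
\PP\Big(\sup_{s\le t}\|Z(s)\|\ge y\Big)\le Ct(\rho/y)^\alpha,\qquad \PP(S_j(t)>1)\le Ct .
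\end{equation}

\subsection{Main result}
For a fixed noise path, $v=u-Z$ solves a Navier--Stokes system with bounded, spatially smooth lower order coefficients. So the classical theory \cite{RRS} applies. Every $u_0\in H^1$ has a unique maximal \emph{strong solution}, with $v\in C_tH^1\cap L^2_tH^2$ locally in time. It keeps any higher Sobolev regularity, and it continues as long as its $L^4_tL^\infty_x$ norm is finite. We write $Q_t(u_0,\cdot)$ for the law of $u(t)$ restricted to the event that the strong solution survives beyond time $t$. These kernels form a sub-Markov semigroup.

\begin{defn}
A \emph{Leray solution} on $[0,1]$ is a pair $(u,Z)$ on some probability space with the following properties. The process $Z$ has the law in \eqref{e:Eq}, and its increments after any time $t$ are independent of $(u,Z)|_{[0,t]}$. Almost surely, $v=u-Z$ belongs to $C_{\rm weak}([0,1];H)\cap L^2(0,1;H^1)$, equation \eqref{e:Eq} holds weakly, and
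\begin{equation}\label{e:EI}
\|v(t)\|^2+2\int_s^t\|v\|_1^2\le\|v(s)\|^2+2\int_s^t\ip{f+\Delta Z-(v+Z)\cdot\nabla Z,\,v}
\end{equation}
for $s=0$ and almost every $s$, and all $t\ge s$. A \emph{Leray kernel} is a Markov kernel $P$ on $H$ such that each $P(u_0,\cdot)$ is the law at time $1$ of a Leray solution starting from $u_0$.
\end{defn}

\begin{prop}
Leray kernels exist. In 2D there is only one, the time-one kernel of the Markov process defined by \eqref{e:Eq}.
\end{prop}
\begin{proof}
Let $v_n+Z$ be the Galerkin approximations. The norms of $v_n$ in $L^\infty_tH\cap L^2_tH^1\cap W^{1,\infty}_tH^{-3}$ are bounded in terms of $\|u_0\|$ and $\sup\|Z\|$. So the laws $\pi_n(u_0)$ of $(Z,v_n)$ are tight, with the Skorokhod topology for $Z$ and that of $C_tH^{-1}\cap L^2_tH$ for $v_n$. By Skorokhod's representation and Leray's argument, every limit point is a Leray solution; the independence property is preserved under weak limits. The set of limit points is nonempty and compact. Its distance from a given law $\pi$ is $\liminf_n{\rm dist}(\pi,\pi_n(u_0))$, which is Borel in $u_0$. The Kuratowski--Ryll-Nardzewski theorem now gives a Borel selection. The last assertion is the uniqueness of weak solutions in 2D.
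\end{proof}

The time-one kernel of any continuous-time Markov family of Leray solutions is a Leray kernel. The following theorem is our \emph{main result}.

\begin{thm}\label{t:Main}
Let Assumption \ref{a:} hold, in 2D or in 3D, and put $p=\alpha/10$. Every Leray kernel $P$ has a unique invariant probability measure $\mu$, and
$$\|P^n(u_0,\cdot)-\mu\|_{\rm TV}\le C(1+\|u_0\|^p)\exp(-n\rho^{-C})\qquad\text{for all }u_0\in H,\ n\in\mathbb N.$$
The constant $C$ depends only on $\alpha$, the box and $e_1,\dots,e_d$.
\end{thm}

Undoing the rescaling gives \eqref{e:Intro}, since $\rho$ can be taken to be a power of $1/\nu$. The same applies when the $b_j$ in \eqref{e:NS} lie between two fixed powers of $\nu$, for example $b_j=\nu^{1/\alpha}$.

The core of the proof is a statement about strong solutions only. The \emph{overlap} of two measures is the total mass of their minimum.

\begin{thm}\label{t:Over}
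There is a time $T_\rho\le C\log\rho$ with the following property. If $\|u_0\|_1,\|u_0'\|_1\le\rho$ and $t\in[T_\rho,T_\rho+1]$, then $Q_t(u_0,\cdot)$ and $Q_t(u_0',\cdot)$ have overlap at least $\rho^{-C}$.
\end{thm}

The coupling behind this theorem has three parts. Below, $R$ is a large power of $\rho$.

(i) With probability $\rho^{-C}$, the noise quickly adds a very large multiple of $(\sin x_3,\cos x_3,0)$ to both solutions. For a time of order $\log R$, their difference then decays essentially as fast as a solution of the heat equation.

(ii) Suppose that the difference is smaller than $(RN)^{-CN^{5/3}}$. By changing the small jumps of one noise, we can remove its frequencies $|k|\le N$ almost instantly. The remainder is halved in time $N^{-2}$.

(iii) After $m$ halvings we may take $N=(m/\log R)^{5/9}$. The times $N^{-2}$ are summable in $m$. So the two solutions meet before the shear has decayed. This is why the exponent in (ii) must be less than $2$.

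\subsection{Some basic estimates of the solutions}
\begin{lem}\label{l:Loc}
Let $D\ge\rho$.
\begin{itemize}
\item[(a)] Let $|\cdot|$ be either $\|\cdot\|_5$ or $[\cdot]_\La$ with $\La\ge\rho$. If $|u_0|\le D$, $\sup\|Z\|\le D$ and $t\le cD^{-2}$, the strong solution exists on $[0,t]$ and
$$|u(t)-\re^{t\Delta}u_0-Z(t)|\le C\sqrt t\,D^2 .$$
The difference $\xi$ of two such solutions with the same noise satisfies
$$|\xi(t)-\re^{t\Delta}\xi(0)|\le C\sqrt t\,D\,|\xi(0)|.$$
This also holds for Galerkin approximations and for complex data, and the solution is holomorphic in $(u_0,Z)$.
\item[(b)] If $\|u_0\|_1\le D$ and $\sup\|Z\|\le D$, the strong solution exists up to $t=cD^{-4}$, and $[u(t)]_\La\le\La$ for $\La=D^C$.
\item[(c)] Let $u$ be a strong solution on $[t-1/D,t]$. Suppose that its norms in $L^4_tL^\infty_x$ and $L^2_tH^1$, and the oscillation of $Z$, are at most $D$ there. Then $[u(t)]_\La\le\La$ for $\La=D^C$.
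\end{itemize}
\end{lem}
\begin{proof}
For (a), apply the contraction principle to
$$u(t)=\re^{t\Delta}u_0+Z(t)+\int_0^t\re^{(t-s)\Delta}\big(\Delta Z+f-B(u,u)\big)\dif s .$$
We use $\|\re^{t\Delta}\|_{H^4\to H^5}\le Ct^{-1/2}$ and $\|B(u,v)\|_4\le C\|u\|_5\|v\|_5$. The latter remains true with the weight $\re^{|k|/\La}$.

Part (b) is the estimate of Foias and Temam \cite{FT}: the function $y=\|\re^{t|\nabla|}(u-Z)\|_1^2$ satisfies $y'\le C(D^2+y)^3$ for $t\le1/\rho$. Halving the radius of analyticity gives the four additional derivatives.

For (c), normalize $Z$ to vanish at $t-D^{-4}$. On $[t-D^{-4},t]$ we have $\int\|u\|_{L^\infty}^2\le1$, and $\|u\|_1^2\le2D^6$ at some point of the first half of this interval. The function $y=\|u-Z\|_1^2$ satisfies $y'\le C\|u\|_{L^\infty}^2(y+D^2)+CD^2$. Hence $\|u\|_1\le CD^3$ on the second half, and (b) applies.
\end{proof}

\begin{lem}\label{l:Lya}
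For every Leray solution there is a random variable $\Xi$ with $\E\,\Xi^p\le C\rho^{3p}$ such that
$$\|u(1)\|\le\re^{-1/4}\|u_0\|+C\Xi,\qquad \int_0^1\|u\|_1^2\le C(\|u_0\|^2+\Xi^2).$$
\end{lem}
\begin{proof}
Put $Z=0$ for negative times, $Z^\e(t)=\e^{-1}\int_{t-\e}^tZ$ and $Y_\e=Z-Z^\e$. Since $Z^\e$ is Lipschitz in time, it is an admissible test function. So \eqref{e:EI} also holds for $v=u-Y_\e$, with $Y_\e$ in place of $Z$ and $f+\p_tZ^\e$ in place of $f$. In the sense of distributions this gives
$$\frac{\dif}{\dif t}\|v\|^2+\frac12\|v\|_1^2\le(C_0\|Y_\e\|-1)\|v\|^2+C\Xi^2,\qquad \Xi=\rho+\e^{-1}\sup\|Z\|+\sup\|Z\|^2 .$$
Choose $\e$ to be the largest number $2^{-m}\le1$ with $C_0\int_0^1\|Y_\e\|\le1/2$. Gronwall's inequality gives both estimates.

It remains to bound the moment. The $L_j$ have a jump larger than $M\ge1$ with probability at most $CM^{-\alpha}$. With these jumps removed, $\E\|Y_{2^{-m}}(t)\|^2\le C\rho^2M^22^{-m}$. Taking $M=(\rho^22^{-m})^{-1/4}$ gives $\PP(\e<2^{-m})\le C(\rho^22^{-m})^{\alpha/4}$. As $2p<\alpha/4$, we get $\E\e^{-2p}\le C\rho^{4p}$. Now use \eqref{e:Tail} and the Cauchy--Schwarz inequality.
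\end{proof}

\section{Construction of one coupling step}
In this section we show that the small jumps can absorb a tiny low-frequency difference in a very short time. Put $\tau_\La=\La^{-50}$. Let $\Psi(u,Z)$ be the value at time $\tau_\La$ of the strong solution starting from $u$.

\begin{thm}\label{t:Cou}
There is a constant $N_0$ with the following property. Let $N_0\le N\le\La$ and $\rho\le\La$. Suppose that
\begin{equation}\label{e:CouHyp}
[u]_\La\le\La,\qquad \xi\in\Pi_NH,\qquad \|\xi\|\le\La^{-N^{5/3}} .
\end{equation}
Then there is a coupling $(Z,Z')$ of two copies of the noise on $[0,\tau_\La]$, measurable in $(u,\xi)$, such that with probability at least $1-\La^{-10}$ both solutions below exist and
$$\|\Psi(u+\xi,Z')-\Psi(u,Z)\|_5\le\La^{-9}\|\xi\| .$$
\end{thm}

We write $\Up=\La^{N^{3/2}}$. The constant $N_0$ is chosen after all other constants of this section. In particular, we freely use $\La^{CN}\le\Up$ and $\Up^C\|\xi\|\le1$.

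Most of the work takes place in $\mathsf H=\Pi_{\La^4}H$, which has dimension at most $C\La^{12}$. The Galerkin equation is
$$\dif x=X(x)\,\dif t+\dif Z,\qquad X(x)=\Delta x+\Pi_{\La^4}(f-B(x,x)).$$
On the complex ball $\|x\|\le3\La$, the field $X$ and its first two derivatives are bounded by $\La^{13}$. Let $K_t$ be the inverse of the derivative of $x(t)$ with respect to $x(0)$, so that $\dot K=-K\,DX(x)$. If $\|x(0)\|\le2\La$, $t\le\tau_\La$ and $\|Z\|\le2$ up to time $t$, then
\begin{equation}\label{e:K}
\|x(t)-x(0)\|\le3,\qquad\|\dot K_t\|\le2\La^{13},\qquad\|K_t-{\rm Id}\|\le\La^{-36}.
\end{equation}
Finally, put $\mathsf B_jv=B(e_j,v)+B(v,e_j)$.

\begin{lem}\label{l:Bra}
If $\|\Pi_N\psi\|\ge\La^{-31}$, there are indices $j_0,\dots,j_n$ with $n\le CN$ such that
$$|\ip{\psi,\mathsf B_{j_1}\cdots\mathsf B_{j_n}e_{j_0}}|\ge\La^{-CN}.$$
\end{lem}
\begin{proof}
Let $l$ be one of the vectors $\pm k^i$. Call the step from $k$ to $k+l$ admissible if $k\times l\ne0$ and $|k|\ne|l|$. Since the lattice is discrete, $|k\times l|$ and $||k|-|l||$ are then at least $c$.

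For $a\perp l$ and $b\perp k$, the symmetrized form $B$ sends the pair $a\re^{{\rm i}l\cdot x}$, $b\re^{{\rm i}k\cdot x}$ to ${\rm i}\re^{{\rm i}(k+l)\cdot x}$ times the projection of $(a\cdot k)b+(b\cdot l)a$ onto $(k+l)^\perp$. Put $\mathbf n=k\times l/|k\times l|$ and $b=\mathbf n\times k$. The choice $a=\mathbf n$ gives the vector $|k\times l|\mathbf n$. The choice $a=\mathbf n\times l$ gives
$$|k\times l|\,\frac{|l|^2-|k|^2}{|k+l|^2}\;\mathbf n\times(k+l).$$
Only the second choice is needed in 2D. So, for an admissible step, every complex mode of norm one with wave vector $k+l$ can be written as $\sum_j\mathsf B_jv_j$, where the $v_j$ have wave vector $k$ and norm at most $C|k|$.

Every $k\ne0$ can be reached from $k^1$ in at most $C|k|$ admissible steps. Indeed, by (A1), vertical steps are admissible whenever $k_h\ne0$. Horizontal steps are admissible at any height larger than $|k^1|$ and $|k^2|$. So we go up, across, and then vertically to the target. A target with $k_h=0$ is reached from $k+k^1$ in one more admissible step.

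Hence every mode of norm one with $|k|\le N$ is a linear combination of vectors $\mathsf B_{j_1}\cdots\mathsf B_{j_n}e_{j_0}$ with $n\le CN$. The moduli of the coefficients add up to at most $(CN)^{CN}$. Since $N\le\La$, the lemma follows.
\end{proof}

The usual induction over brackets would lose a power of the small parameter at each of the $n$ steps, which is far too much here. The next lemma treats all the brackets at once.

\begin{lem}\label{l:Ball}
Let $x(0),\psi\in\mathsf H$ satisfy $\|x(0)\|\le2\La$, $\|\psi\|\le2$ and $\|\Pi_N\psi\|\ge\La^{-31}$. There are an index $j_0$ and a time $h\le\La^{-14-\sqrt N/3}$ such that
$$\PP\Big(\sup_{[0,h]}\|Z\|<1,\ |\ip{\psi,K_he_{j_0}}|\ge\Up^{-C}\Big)\ge\frac12 .$$
\end{lem}
\begin{proof}
Take $j_0,\dots,j_n$ from Lemma \ref{l:Bra}. Let $h$ be complex with $|h|\le\La^{-14}$. Let $z$ be a path on $[0,1]$ in the complex span of the $e_j$, with $\sup\|z\|\le1$. Solve
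$$y'=hX(x(0)+y+z),\qquad K'=-hK\,DX(x(0)+y+z),\qquad y(0)=0,\quad K(0)={\rm Id},$$
and put $G(h,z)=\ip{\psi,K(1)e_{j_0}}$, with the pairing extended bilinearly. The function $G$ is holomorphic and $|G|\le4$. By self-similarity of the noise, we have to bound $G(h,h^{1/\alpha}Z)$ from below, where $Z$ now denotes the noise on $[0,1]$. By \eqref{e:Tail}, the event $\Omega_0=\{\sup\|Z\|\le\La^2\}$ has probability at least $0.99$.

\emph{Step 1. An exact Taylor coefficient.}
Divide $[0,1]$ into $3n$ equal cells. Let $t_i$ and $t_i'$ be the times of the largest jumps of $S_{j_i}$ in the cells numbered $3i-2$ and $3i$. The intervals $I_i=[t_i,t_i')$ are disjoint and have length at least $1/(3n)$. Put $z_i=e_{j_i}1_{I_i}$, and let $\p=\p_{z_1}\cdots\p_{z_n}$ be the product of the corresponding directional derivatives. If $n=0$, then $\p$ is the identity.

Write $G=\sum_mh^mG_m(z)$. Since $X$ is quadratic, induction shows that the coefficient of $h^m$ in $y$ has degree at most $m+1$ in $z$, and that $G_m$ has degree at most $m$. The terms of top degree are obtained by dropping $x(0)$, $f$ and $\Delta$. Consider this reduced system with $z=\sum_ic_iz_i$. Because $B(e_j,e_j)=0$, we have $y\equiv0$. So $K(1)$ is the ordered product of the matrices $\exp(hc_i|I_i|\Pi_{\La^4}\mathsf B_{j_i})$. Therefore, for \emph{every} path $z$, we have $\p G_m(z)=0$ when $m<n$, and
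$$\p G_n(z)=\gamma:=|I_1|\cdots|I_n|\,\ip{\psi,\mathsf B_{j_1}\cdots\mathsf B_{j_n}e_{j_0}} .$$
The projection has no effect here, since all frequencies involved are at most $CN$. For $\sup\|z\|\le1/2$, Cauchy's estimate gives $|\p G|\le4\cdot2^n$. By the Schwarz lemma, there is a constant $C_1\ge1$ such that
\begin{equation}\label{e:Sch}
|h^{-n}\p G|\le\La^{C_1N},\qquad|h^{-n}\p G-\gamma|\le\La^{C_1N}|h|,\qquad|\gamma|\ge\La^{-C_1N}.
\end{equation}

\emph{Step 2. Choice of the time scale.}
For ${\rm Re}\,\omega>0$ put $h=\La^{-14-\omega}$ and $h^{1/\alpha}=\La^{-(14+\omega)/\alpha}$. On $\Omega_0$, consider
$$\Theta=\La^{-C_1N}h^{-n}(\p G)(h,h^{1/\alpha}Z)$$
as a function of $\zeta=(\omega-\sqrt N)/(\omega+\sqrt N)$. It is holomorphic and bounded by $1$ in the unit disc. The value $\omega=3C_1N$ corresponds to a point $\zeta_1\in[1/4,1-cN^{-1/2}]$. There $|\Theta|\ge\La^{-CN}$, by \eqref{e:Sch}. Hadamard's three circles theorem gives a point $\zeta_0$ with $|\zeta_0|=1/4$ and $|\Theta(\zeta_0)|\ge\Up^{-C}$.

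A subharmonic function $\phi\le0$ in the unit disc satisfies $\int_{-1/2}^{1/2}|\phi|\le C|\phi(\zeta_0)|$. Indeed, this holds for Poisson kernels and for Green functions, uniformly in the pole, and hence for $\phi$ by the Riesz representation. With $\phi=\log|\Theta|$ we obtain
$$\int_{-1/2}^{1/2}\big|\log|\Theta(\zeta)|\big|\,\dif\zeta\le C\log\Up\qquad\text{on }\Omega_0 .$$
By Fubini's theorem and Markov's inequality, there is a \emph{deterministic} $\omega\in[\sqrt N/3,3\sqrt N]$ such that
\begin{equation}\label{e:dG}
\PP\big(\Omega_0,\ |(\p G)(h,h^{1/\alpha}Z)|\ge\Up^{-C}\big)\ge0.98 .
\end{equation}
We have used $h^n\ge\Up^{-C}$. Fix this $h$.

\emph{Step 3. From the derivative to the function.}
Put $\theta=\La^{-\sqrt N/6}$. On $\Omega_0$ we have $\sup\|h^{1/\alpha}Z\|\le\theta/2$. Let $\mathsf p$ be the Taylor polynomial of $G(h,\cdot)$ at zero, of degree $M=n+\lceil C_2N\rceil$. By Cauchy's estimate,
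\begin{equation}\label{e:Rem}
|G-\mathsf p|+|\p G-\p\mathsf p|\le16\cdot2^n\theta^{M-n}\le\Up^{1-C_2/6}\qquad\text{if }\sup\|z\|\le\theta/2 .
\end{equation}
Let $g\in\R^{2n}$ be the vector of the marks in \eqref{e:Sub} at the times $t_i,t_i'$. Condition on the subordinators and on all other marks. Then $\mathsf p(h^{1/\alpha}Z)$ is a polynomial of degree at most $M$ in the standard Gaussian vector $g$.

With probability at least $0.99$, the $2n$ selected jumps of the subordinators all exceed $\La^{-C}$. In that case each $\p_{z_i}$ is the derivative along a constant vector of $\R^{2n}$ of length at most $h^{-1/\alpha}\La^C$. On polynomials of degree at most $M$, differentiation along a unit vector has norm at most $\sqrt M$ in the Gaussian space $L^2(g)$. Hence
$$\|\p\mathsf p\|_{L^2(g)}\le\Up^CM^{n/2}\|\mathsf p\|_{L^2(g)} .$$
Let $C_2$ be large. By \eqref{e:dG} and \eqref{e:Rem}, outside an event of probability $0.04$, the conditional probability of $|\p\mathsf p|\ge\Up^{-C}/2$ is at least $1/2$. So $\|\mathsf p\|_{L^2(g)}\ge M^{-n/2}\Up^{-C_3}$ with probability at least $0.95$, where $C_3$ does not depend on $C_2$.

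The Carbery--Wright inequality \cite[Theorem 8]{CW} states that a real polynomial $\mathsf p\neq0$ of degree at most $M$ in a Gaussian vector satisfies $\PP(|\mathsf p|\le\delta\|\mathsf p\|_{L^2})\le CM\delta^{1/M}$, with an absolute constant $C$. Consequently
$$|\mathsf p(h^{1/\alpha}Z)|\ge(CM)^{-M}M^{-n/2}\Up^{-C_3}\ge\Up^{-C_3-1}$$
with probability at least $0.94$. We take $C_2\ge6(C_3+3)$ and use \eqref{e:Rem} on $\Omega_0$ once more.
\end{proof}

Given a threshold $y_0>0$, list the jumps of $S_1,\dots,S_d$ in $[0,\tau_\La]$ of size at least $y_0$. Let $t_i$, $j_i$ and $y_i$ be their times, indices and sizes. Put
$$a_i=b_{j_i}\sqrt{y_i}\,K_{t_i}e_{j_i},\qquad\Gamma_t=\sum_{t_i\le t}a_i\otimes a_i .$$

\begin{lem}\label{l:Cone}
There are numbers $y_0$ and $\e$, both of the form $\Up^{-C}$, such that the following holds when $\|x(0)\|\le\La$. With probability at least $1-\La^{-20}$, we have $\sup_{[0,\tau_\La]}\|Z\|<1$, $\max_jS_j(\tau_\La)\le1$ and, for $t=\tau_\La$,
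\begin{equation}\label{e:Cone}
\|\Pi_N\phi\|^2\le\La^{-60}\|\phi\|^2+\e^{-1}\ip{\Gamma_t\phi,\phi}\qquad\text{for all }\phi\in\mathsf H .
\end{equation}
\end{lem}
\begin{proof}
By \eqref{e:Tail}, the first two properties fail with probability at most $C\La^{-48}$. The interval $[0,\tau_\La]$ contains at least $\La^{100}$ consecutive blocks of length $\La^{-\sqrt N/3}$. Call a block \emph{successful} if one of the following happens: \eqref{e:Cone} holds at its start; the running supremum of $\|Z\|$ has reached $1$ by its end; or $\det(\e+\Gamma_t)$ at least doubles during it. We claim that each block is successful with conditional probability at least $c$, given the past.

Suppose that the block starts at $t$, that $\sup_{[0,t]}\|Z\|<1$, and that \eqref{e:Cone} fails. Then there is a unit vector $\phi$, determined by the past, with $\|\Pi_N\phi\|>\La^{-30}$ and $\ip{\Gamma_t\phi,\phi}<\e$. By \eqref{e:K}, Lemma \ref{l:Ball} applies to $x(t)$ and $\psi=K_t^*\phi$. So, with conditional probability at least $1/2$, we have $|\ip{\phi,K_{t+h}e_{j_0}}|\ge\Up^{-C}$.

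Put $h'=\Up^{-C-1}$ and $y_0=(h')^{2/\alpha}$. Independently, with probability at least $c$, the process $S_{j_0}$ has a jump of size at least $y_0$ in $(t+h,t+h+h']$. Unless $\|Z\|$ has reached $1$, \eqref{e:K} shows that the corresponding vector satisfies
$$\ip{\phi,a_i}^2\ge\tfrac14\La^{-2}y_0\Up^{-2C}\ge2\e$$
for a suitable $\e$ of the stated form. Thus the form $\e+\Gamma_t$ at least doubles on $\phi$. Since it is nondecreasing in $t$, its determinant at least doubles. This proves the claim.

By comparison with a binomial variable, there are more than $\La^{15}$ successful blocks with probability at least $1-\La^{-50}$. When the first two properties hold, $\|\Gamma_t\|\le C\La^2$. The determinant can then double at most $C\La^{12}\log(C\La^2/\e)\le\La^{15}$ times. So \eqref{e:Cone} holds at the start of some block, and hence at time $\tau_\La$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:Cou}]
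Take $x(0)=\Pi_{\La^4}u$. Let $g\in\R^m$ be the vector of the marks of the listed jumps. The noise $Z'$ will have the same subordinators and the same remaining marks as $Z$, and we condition on these. We may assume that $\max_jS_j(\tau_\La)\le1$ and $m\le1/y_0$. This fails with probability at most $C\tau_\La$, and in that case we put $Z'=Z$.

\emph{Step 1. The shift of the marks.}
The path $Z$ is an affine function of $g$, with Lipschitz constant at most $C\La$ in the supremum norm. So the set
$$O=\{g:\ \sup\|Z\|<1,\ |g|^2<\Up/y_0\}$$
is open and convex. For $g\in O$, let $\mathcal A:\R^m\to\mathsf H$ be the matrix with columns $a_i$. Then $\Gamma:=\Gamma_{\tau_\La}=\mathcal A\mathcal A^*$. Put
$$\lambda=\e\La^{-60},\qquad\phi=(\Gamma+\lambda)^{-1}\xi,\qquad\Phi(g)=-\mathcal A^*\phi .$$
The matrix $\mathcal A$ and its derivative in $g$ are bounded by $\La^C$. Hence $|\Phi|+\|D\Phi\|\le\Up^C\|\xi\|$ on $O$.

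It follows that $g\mapsto g+\Phi(g)$ is injective on $O$, and that $m\|D\Phi\|+(1+|g|)|\Phi|\le\Up^{-2}$. Let $\mathcal N$ be the standard Gaussian measure on $\R^m$. By the change of variables formula, the image of $(1-\Up^{-1})\mathcal N|_O$ under $g\mapsto(g,g+\Phi(g))$ has both marginals dominated by $\mathcal N$. Adding the normalized product of the two defects gives a coupling $(g,g')$ of $\mathcal N$ with itself, measurable in $(u,\xi)$. We define $Z'$ using the marks $g'$.

By Lemma \ref{l:Cone}, with probability at least $1-\La^{-10}$ we have $g\in O$, $g'=g+\Phi(g)$ and \eqref{e:Cone}. We work on this event. Both solutions exist by Lemma \ref{l:Loc}(a).

\emph{Step 2. The error.}
Since $\xi=\Pi_N\xi$, inequality \eqref{e:Cone} gives
$$\ip{(\Gamma+\lambda)\phi,\phi}=\ip{\xi,\Pi_N\phi}\le\e^{-1/2}\|\xi\|\ip{(\Gamma+\lambda)\phi,\phi}^{1/2}.$$
Therefore $\|\xi+\mathcal A\Phi\|=\lambda\|\phi\|\le\La^{-30}\|\xi\|$.

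Let $\Psi^G$ be the Galerkin counterpart of $\Psi$. Its derivative with respect to $(u,g)$ in the direction $(\xi,\Phi)$ is $K_{\tau_\La}^{-1}(\xi+\mathcal A\Phi)$. Its second derivatives are bounded by $\La^C$. As $\|\cdot\|_5\le\La^{20}\|\cdot\|$ on $\mathsf H$, we get
$$\|\Psi^G(u+\xi,Z')-\Psi^G(u,Z)\|_5\le2\La^{-10}\|\xi\|+\Up^C\|\xi\|^2\le3\La^{-10}\|\xi\| .$$

Finally, consider complex data with $[u]_\La<2\La$ and $\sup\|Z\|<3$. By Lemma \ref{l:Loc}(a), the solution is bounded by $C\La$ in $[\cdot]_\La$. So its part with frequencies above $\La^4$ has $H^5$ norm at most $C\La\re^{-\La^3}$. Subtracting the two integral equations and using $C\La\sqrt{\tau_\La}\le1/2$ gives $\|\Psi-\Psi^G\|_5\le C\La\re^{-\La^3}$. By Cauchy's estimate, $\Psi-\Psi^G$ changes by at most $\re^{-\La^3}\Up^C\|\xi\|\le\La^{-10}\|\xi\|$ between $(u,Z)$ and $(u+\xi,Z')$. This completes the proof.
\end{proof}

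\section{Some estimates near a strong helical flow}
Put $U=(\sin x_3,\cos x_3,0)$ in 3D and $U=(\sin x_3,0,0)$ in 2D. With $r(t)=r(0)\re^{-t}$, the field $r(t)U$ solves the unforced equation.

For $v\in H$, let $\bar v$ be its horizontal average, and put
$$w=v_3,\qquad\eta=\p_1v_2-\p_2v_1,\qquad\zeta=\eta+\Delta w .$$
Note that $\bar w=0$. By (A1), the symbol $q(k)=1-|k|^{-2}$ lies in $[c,1]$ when $k_h\ne0$. Define
\begin{gather*}
\tn{v}^2=\|\bar v\|^2+\sum_{k_h\ne0}|k_h|^4\big(|\hat\zeta(k)|^2+q(k)|k|^4|\hat w(k)|^2\big),\qquad\tn{v}_s=\tn{\,|\nabla|^sv},\\
a(v)^2=\sum_{k_h\ne0}|k_h|^5|k|^2|\hat w(k)|^2 .
\end{gather*}
Let $|\cdot|_Y$ be the norm of $L^2_{x_3}H^2_{x_h}$. The identity $|k_h|^2|\hat v_h|^2=|\hat\eta|^2+k_3^2|\hat w|^2$ gives
\begin{equation}\label{e:Norm}
\tn v\asymp\|v\|_{L^2_{x_3}H^3_{x_h}}+|\Delta w|_Y,\qquad c\|v\|\le\tn v\le C\|v\|_4 .
\end{equation}
The one-dimensional Sobolev inequality and the Cauchy--Schwarz inequality in $k_3$ give
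\begin{equation}\label{e:Sob}
\|v\|_{L^\infty_{x_3}H^3_{x_h}}\le C\tn v^{1/2}\tn v_1^{1/2},\qquad\|\nabla_hw\|_{L^\infty_{x_3}H^2_{x_h}}\le Ca(v),\qquad a(v)\le C\tn v .
\end{equation}

\begin{thm}\label{t:Lam}
There is a constant $C_*$ such that the following holds for all large $\rho$. Let $A\ge\rho^{C_*}$, $r(T)\ge A^{1000}$ and $\log r(0)\le\rho$. There is a set $\mathcal T$ of noise paths, of probability at least $3/4$, with these properties whenever $Z\in\mathcal T$ and $\|u(0)-r(0)U\|_5\le A$.
\begin{itemize}
\item[(a)] The strong solution $u$ exists on $[0,T]$.
\item[(b)] Let $u'$ be a strong solution with the same noise, started at time $s$ in $H^5$, and put $\xi=u'-u$. Suppose either that $s=0$ and $\|u'(0)-r(0)U\|_5\le A$, or that $s\ge1$ and $\tn{\xi(s)}\le1/A$. Then $u'$ exists on $[s,T]$, and for $t\in[s,T]$,
\begin{align*}
\tn{\xi(t)}&\le CA\re^{-(t-s)/2}\tn{\xi(s)},\\
\|\bar\xi(t)-\re^{(t-s)\Delta}\bar\xi(s)\|&\le CA^{-2}\tn{\xi(s)},\\
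\tn{\xi(t)-\bar\xi(t)}&\le CA^{-2}\tn{\xi(s)}\qquad\text{if }t-s\ge r(s)^{-1/40}.
\end{align*}
\item[(c)] On any interval of length at most $1$ with left endpoint $t$, the norms of $u$ and $u'$ in $L^4_tL^\infty_x$ and $L^2_tH^1$, and the oscillation of $Z$, are at most $Cr(t)$.
\end{itemize}
\end{thm}

We prove this in 3D and deduce the 2D case at the end. Three lemmas are needed. They concern the linear equation
\begin{equation}\label{e:Lin}
\p_tv+r(t)\big(B(U,v)+B(v,U)\big)-\Delta v=F
\end{equation}
and the nonlinearity. Let $I$ be an interval of length at most $1$ with left endpoint $s$. We abbreviate $r=r(s)\ge1$, and put
\begin{gather*}
\|v\|_I=\sup_I\tn v+\Big(\int_I\tn v_1^2\Big)^{1/2}+\sup_{J\subset I}(r|J|)^{1/8}\Big(\frac1{|J|}\int_Ja(v)^2\Big)^{1/2},\\
\|F\|_{I,-1}=\Big(\int_I\tn F_{-1}^2\Big)^{1/2},
\end{gather*}
where $J$ runs over intervals. Up to a constant, the norm on a union of two adjacent intervals is bounded by the sum of the two norms.

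\begin{lem}\label{l:Lin}
Solutions of \eqref{e:Lin} satisfy $\|v\|_I\le C(\tn{v(s)}+\|F\|_{I,-1})$. If $F=0$, then also
\begin{equation}\label{e:ED}
\tn{v(t)-\bar v(t)}\le Cr^{-1/16}(t-s)^{-1/2}\tn{v(s)},\qquad t\in I.
\end{equation}
\end{lem}
\begin{proof}
Let $G=B(U,v)+B(v,U)$. A direct computation, using $U'=(U_2,-U_1,0)$ and $U''=-U$, gives
\begin{equation}\label{e:Str}
\bar G=0,\qquad\Delta G_3=U\cdot\nabla(\Delta w+w),\qquad\eta(G)=U\cdot\nabla(\eta-w),\qquad\zeta(G)=U\cdot\nabla\zeta .
\end{equation}
Since $\Delta w+w=q\Delta w$, the map $v\mapsto G$ is skew-symmetric for $\tn\cdot$. The energy estimate therefore bounds the first two terms of $\|v\|_I$.

Fix $k_h\ne0$ and write $k=(k_h,n)$. Let $h_n$ be the Fourier coefficients of $\Delta w+w$, with $q_n=q(k)$, or those of $\zeta$, with $q_n=1$. After a translation in $x_3$, in both cases
$$\dot h_n=\tfrac12r(t)|k_h|\,q_n(h_{n-1}-h_{n+1})-|k|^2h_n+F_n ,$$
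where $F_n$ is the corresponding coefficient of the force. Put
$$\mathcal E=\sup_I\sum_n|h_n|^2+\int_I\sum_n\big(|k|^2|h_n|^2+|k|^{-2}|F_n|^2\big).$$
Let $J\subset I$ and $L=(r|J|)^{1/2}\ge1$. Define
$$\sigma_n=L\arctan\frac{n+1/2}{L},\qquad d_n=\sigma_n-\sigma_{n-1}>0,\qquad\mathcal M=\sum_n\sigma_n\,{\rm Re}(h_n\overline{h_{n+1}}).$$
Then $|\mathcal M|\le CL\mathcal E$. The viscous term and the force change $\mathcal M$ by at most $CL\mathcal E$ over $J$. By summation by parts, the transport term contributes to $\dot{\mathcal M}$ the quantity $\frac12r(t)|k_h|$ times
\begin{align*}
&\sum_n\Big(d_nq_n{\rm Re}(h_{n-1}\overline{h_{n+1}})+(\sigma_nq_{n+1}-\sigma_{n-1}q_{n-1})|h_n|^2\Big)\\
&\qquad=\frac12\sum_n\Big(d_nq_n|h_{n-1}+h_{n+1}|^2+\epsilon_n|h_n|^2\Big),
\end{align*}
where
$$\epsilon_n=(\sigma_n+\sigma_{n-1})(q_{n+1}-q_{n-1})+q_{n+1}(d_n-d_{n+1})+q_{n-1}(d_n-d_{n-1})\ge-C/L .$$
Indeed, both factors of the first product have the sign of $n$, and $|d_n-d_{n+1}|\le C/L$. Since $d_n\ge c$ for $|n|\le4L$, integration over $J$ gives
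$$\frac1{|J|}\int_J\sum_{|n|\le4L}|h_{n-1}+h_{n+1}|^2\le C\Big(\frac L{r|J|}+\frac1L\Big)\mathcal E\le\frac{C\mathcal E}L .$$
Now $h_n$ equals $\pm h_{n+2j}$ plus an alternating sum of $j$ terms $h_{i-1}+h_{i+1}$. Squaring and averaging over $1\le j\le\sqrt L$, we obtain
\begin{equation}\label{e:Mode}
\frac1{|J|}\int_J|h_n|^2\le C(r|J|)^{-1/4}\mathcal E,\qquad|n|\le L .
\end{equation}

With the first choice of $h_n$, the contribution of $k_h$ to $a(v)^2$ is at most $C|k_h|^4\sum_n|k_h||k|^{-2}|h_n|^2$. The weights $|k_h||k|^{-2}$ have bounded sum over $n$, and are at most $1/L$ for $|n|>L$. So \eqref{e:Mode}, summed over $k_h$, bounds the third term of $\|v\|_I$. Intervals with $r|J|<1$ are covered by \eqref{e:Sob}.

If $F=0$, then $\tn{v-\bar v}$ is nonincreasing, and we may assume that $J=[s,t]$ has length at least $r^{-1/8}$. Use \eqref{e:Mode} for $|n|\le r^{1/8}$, and the dissipation for the other $n$. The average of $\tn{v-\bar v}^2$ over $J$ is then at most $C(r^{1/8}(r|J|)^{-1/4}+r^{-1/4}|J|^{-1})\tn{v(s)}^2$. This gives \eqref{e:ED}.
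\end{proof}

One term of the nonlinearity needs separate treatment. Let $B^1(v,v')$ be the field with zero horizontal average and $\eta=0$ whose third component is determined, on the modes $k_h\ne0$, by
$$\Delta B^1_3=-\p_3(\nabla_hw\cdot\p_3v_h').$$
Put $B^0=B-B^1$.

\begin{lem}\label{l:Bil}
We have $\tn{B^1(v,v')}_{-1}\le Ca(v)|\p_3v_h'|_Y$ and
$$\|B^0(v,v')\|_{I,-1}\le C|I|^{1/4}\|v\|_I\|v'\|_I,\qquad\|\overline{B(v,v')}\|_{I,-1}\le Cr^{-1/8}\|v\|_I\|v'\|_I .$$
\end{lem}
\begin{proof}
The spaces $H^2_{x_h}$ and $H^3_{x_h}$ are algebras, so the first bound follows from \eqref{e:Sob}. The horizontal average of $B(v,v')$ is $\p_3\overline{wv_h'}$. Its $H^{-1}$ norm is at most $Ca(v)\tn{v'}$, which gives the last bound.

For $B^0$, let $G=v\cdot\nabla v'={\rm div}(v\otimes v')$. The Leray projection does not change $\eta$, and
$$||\nabla|^{-1}\eta(G)|_Y\le C\|v\otimes v'\|_{L^2_{x_3}H^3_{x_h}} .$$
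Since ${\rm div}_hv_h'=-\p_3w'$, we also have
\begin{align*}
\Delta B(v,v')_3&=\Delta_hG_3-\p_3{\rm div}_hG_h\\
&=\Delta_h(v\cdot\nabla w')-\p_3\Big(\sum_{i,j\le2}\p_iv_j\,\p_jv_i'-v\cdot\nabla\p_3w'+\nabla_hw\cdot\p_3v_h'\Big).
\end{align*}
The last term is $\Delta B^1_3$. By \eqref{e:Norm}, the norms $\|\nabla w'\|_{L^2_{x_3}H^3_{x_h}}$, $|\nabla_hv'|_Y$ and $|\nabla^2w'|_Y$ are at most $C\tn{v'}$. Hence $\tn{B^0(v,v')}_{-1}\le C\|v\|_{L^\infty_{x_3}H^3_{x_h}}\tn{v'}$. Now use \eqref{e:Sob} and H\"older's inequality in time.
\end{proof}

The term $B^1$ gains nothing from the shortness of $I$. It is small because $a(v)$ is small on average over very short intervals, on which $\p_3v'_h$ cannot concentrate. Put
$$\kappa=1/160,\qquad t_1=r^{-19/20},\qquad I_0=I\cap[s,s+t_1].$$

\begin{lem}\label{l:Crit}
Let $\xi$ solve \eqref{e:Lin} on $I$ with $F=F^0+F^1+\p_tZ_*$. Here $F^1$ has zero horizontal average and $\eta(F^1)=0$, and $Z_*$ is either $Z$ or $0$. Suppose that
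$$\|\xi\|_I+\sup_I\|Z_*\|+r^\kappa\|F^0\|_{I,-1}\le M.$$
Then, for every $v$,
$$\|B^1(v,\xi)\|_{I\setminus I_0,-1}\le Cr^{-\kappa}M\|v\|_I,\qquad\|B^1(v,\xi)\|_{I_0,-1}\le C\big(r^{-\kappa}M+\tn{\xi(s)}\big)\|v\|_I .$$
The term $\tn{\xi(s)}$ can be omitted if $\tn{\xi(s)}_1\le M$, or if the hypotheses hold on $[s-t_1,s]\cup I$.
\end{lem}
\begin{proof}
Put $\theta(\xi)=(\bar\xi,|\nabla_h|^{-1}\eta(\xi))$. Then $|\p_3\xi_h|_Y\le C(|\p_3\theta(\xi)|_Y+\tn\xi)$ and $|\nabla_h\theta(\xi)|_Y\le C\tn\xi$. Let $\mathcal D=\p_t+r(t)U\cdot\nabla-\Delta$. Fix a time $t'$, and put $\tilde Z=Z_*-Z_*(t')$. By \eqref{e:Str},
$$\mathcal D\,\theta(\xi-\tilde Z)=g+\theta(F^0),\qquad g=\big(0,\,r(t)U\cdot\nabla|\nabla_h|^{-1}\xi_3\big)-\big(r(t)U\cdot\nabla-\Delta\big)\theta(\tilde Z),$$
and $|\nabla g|_Y\le CrM$.

For $0\le t-t'\le2t_1$, write $\theta(\xi-\tilde Z)=\theta^1+\theta^2+\theta^3$. The part $\theta^1$ carries the data at $t'$ and has no force. The parts $\theta^2$ and $\theta^3$ have zero data and forces $g$ and $\theta(F^0)$. The operator $\mathcal D$ commutes with $\nabla_h$, and $[\p_3,\mathcal D]=r(t)U'\cdot\nabla_h$. So energy estimates give
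\begin{equation}\label{e:Th}
\begin{gathered}
|\p_3\theta^1|_Y\le C\tn{\xi(t')}_1+Crt_1M,\qquad|\p_3\theta^2|_Y\le C(rt_1)^2M,\\
\int|\p_3\theta^1|_Y^2\le C\tn{\xi(t')}^2,\qquad\int|\p_3\theta^3|_Y^2\le C\int\tn{F^0}_{-1}^2 .
\end{gathered}
\end{equation}

Divide $I$ into intervals of length $t_1$, the last one possibly shorter. Let $J$ be one of them, with predecessor $J^-$. Choose $t'\in J^-$ at which $\tn\xi_1^2$ is at most its average over $J^-$. Since $\int_Ja(v)^2\le t_1(rt_1)^{-1/4}\|v\|_I^2$, we obtain
\begin{align*}
\int_Ja(v)^2|\p_3\xi_h|_Y^2\le{}&C\|v\|_I^2\Big((rt_1)^{-1/4}\int_{J^-}\tn\xi_1^2+\int_{J^-\cup J}\tn{F^0}_{-1}^2\Big)\\
&+C(rt_1)^4M^2\int_Ja(v)^2 .
\end{align*}
We sum over $J$, using $(rt_1)^{-1/4}=r^{-2\kappa}$ and $(rt_1)^4\int_Ia(v)^2\le r^{-1/20}\|v\|_I^2$. With Lemma \ref{l:Bil}, this gives the first estimate. It also covers $I_0$ when the hypotheses hold on $[s-t_1,s]\cup I$.

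Otherwise take $t'=s$ on $I_0$. The integral bound for $\theta^1$ in \eqref{e:Th} gives the second estimate. If $\tn{\xi(s)}_1\le M$, we use the pointwise bound instead.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:Lam}]
\emph{Step 1. The good noise paths.}
Let $z$ solve \eqref{e:Lin} with $F=\p_tZ$ and $z(0)=0$. Let $\mathcal T$ be the set of paths such that $\sup_{[0,T]}\|Z\|\le A$ and $\|z\|_I\le A$ for all $I\subset[0,T]$ of length at most $1$.

We have $T\le\rho$. So, outside an event of probability $C/\rho$, no $L_j$ has a jump larger than $\rho^{2/\alpha}$ before time $T+1$. Remove such jumps. Then $Z$ is a martingale whose variance per unit time is at most $\rho^C$. By skew-symmetry, It\^o's formula and the Burkholder--Davis--Gundy inequality,
$$\E\Big[\sup_{[0,T+1]}\big(\|Z\|^2+\tn z^2\big)+\int_0^{T+1}\tn z_1^2\Big]\le\rho^C .$$
For the third term of $\|z\|_I$, it suffices to consider dyadic intervals $J$ with $1/r(0)\le|J|\le1$. Indeed, shorter intervals are covered by \eqref{e:Sob}, and any other interval lies in two dyadic ones of comparable length. On $J$, write $z$ as the unforced evolution from the left endpoint plus a stochastic convolution $z_J$. Lemma \ref{l:Lin} bounds the first part. Together with It\^o's isometry, it also gives
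$$\E\Big[\frac{(r|J|)^{1/4}}{|J|}\int_Ja(z_J)^2\Big]\le\rho^C|J| ,$$
where $r$ is evaluated at the left endpoint of $J$. The sum over all these $J$ is at most $\rho^C$, since there are at most $C\rho$ dyadic scales. By Markov's inequality, $\PP(\mathcal T)\ge3/4$ if $C_*$ is large.

\emph{Step 2. The solution $u$.}
Let $Z\in\mathcal T$, $v=u-r(t)U$ and $y=v-z$. Then $y$ solves \eqref{e:Lin} with $F=f-B(v,v)$. Cover $[0,T]$ by consecutive intervals $I=[s,s+\tau]$, where $\tau=r(s)^{-1/40}$. Note that $\tau^{1/4}=r^{-\kappa}\le A^{-6}$. Fix $C_1\ge2$ with $\tn{y(0)}\le C_1A$. We show by induction that
$$\|\bar y(s)\|\le C_1A,\qquad\tn{y(s)-\bar y(s)}\le C_1A,\qquad\|v\|_I\le CA .$$

Assume the first two bounds at $s$, and the third on the previous interval. Let $I'=[s,t]\subset I$ lie within the lifetime of $u$. Apply Lemma \ref{l:Crit} to $\xi=v$, with $F^0=f-B^0(v,v)$ and $M=C(A+\|y\|_{I'})^2$. The initial term can be omitted: for $s=0$ because $\tn{v(0)}_1\le CA$, and for $s>0$ by the bound on the previous interval. With Lemmas \ref{l:Lin} and \ref{l:Bil}, we get
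$$\|F\|_{I',-1}\le Cr^{-\kappa}(A+\|y\|_{I'})^3,\qquad\|y\|_{I'}\le C\tn{y(s)}+C\|F\|_{I',-1}.$$
By continuity in $t$, we have $\|y\|_{I'}\le C\tn{y(s)}+1$ and $\|F\|_{I',-1}\le CA^{-3}$. In view of \eqref{e:Sob}, the $L^4_tL^\infty_x$ norm stays finite. So $u$ exists on $I$, and $\|v\|_I\le CA$.

By \eqref{e:ED} and Duhamel's formula, $\tn{y-\bar y}\le CAr^{-1/20}+CA^{-3}\le1$ at time $s+\tau$. The average $\bar y$ solves a heat equation, so Lemma \ref{l:Bil} gives
$$\|\bar y(s+\tau)\|\le\re^{-\tau}C_1A+(1-\re^{-\tau})\|f\|+CA^2r^{-1/8}\le C_1A .$$
Here we used $\|f\|\le A$ and $r^{-1/8}=\tau r^{-1/10}$. This closes the induction and proves (a).

\emph{Step 3. Differences over one interval.}
Let $I=[s,t]$ have length at most $3\tau$, where $\tau=r(s)^{-1/40}$, and suppose that $s=0$ or $s\ge t_1$. Put $v'=u'-r(\cdot)U$, and assume for the moment that $\|v'\|_I\le CA$. The difference $\xi$ solves \eqref{e:Lin} with $F=-B(v',\xi)-B(\xi,v)$.

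Apply Lemma \ref{l:Crit} to $B^1(v',\xi)$ with $M=CA\|\xi\|_I$. Apply it also to $B^1(\xi,v)$ with $M=CA^2$; by Step 2, there is no initial term in this case. Together with Lemma \ref{l:Bil}, this gives
$$\|F\|_{I\setminus I_0,-1}\le CA^2r^{-\kappa}\|\xi\|_I,\qquad\|F\|_{I_0,-1}\le CA^2r^{-\kappa}\|\xi\|_I+CA\tn{\xi(s)} .$$
By Lemma \ref{l:Lin},
\begin{equation}\label{e:XiI}
\|\xi\|_I\le CA\tn{\xi(s)} .
\end{equation}
In the first case of (b), the assumption on $v'$ holds by Step 2. If instead $\tn{\xi(s)}\le2/A$, then \eqref{e:XiI} improves the bound $\|\xi\|_I\le A$ to $\|\xi\|_I\le C$. So the assumption, and the existence of $u'$ on $I$, follow by continuity.

By Lemma \ref{l:Bil} and \eqref{e:XiI},
\begin{equation}\label{e:Mean}
\|\bar\xi(t)-\re^{(t-s)\Delta}\bar\xi(s)\|\le CA^2r^{-1/8}\tn{\xi(s)}\le A^{-2}\tau\tn{\xi(s)} .
\end{equation}
If $t-s\ge\tau$, we apply \eqref{e:ED} and Duhamel's formula from time $s+t_1$ and obtain
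\begin{equation}\label{e:Osc}
\tn{\xi(t)-\bar\xi(t)}\le C(Ar^{-1/20}+A^3r^{-\kappa})\tn{\xi(s)}\le A^{-2}\tn{\xi(s)} .
\end{equation}

\emph{Step 4. Iteration.}
If $t-s<r(s)^{-1/40}$, then (b) follows from \eqref{e:XiI} and \eqref{e:Mean}. Otherwise divide $[s,t]$ into intervals $[s_i,s_{i+1}]$ whose lengths $\tau_i$ lie between $r(s_i)^{-1/40}$ and three times this number. Let $\delta_i$ be the larger of $\|\bar\xi(s_i)\|$ and $\tn{\xi(s_i)-\bar\xi(s_i)}$. By \eqref{e:Mean} and \eqref{e:Osc},
$$\delta_{i+1}\le\max\big(\re^{-\tau_i}+2A^{-2}\tau_i,\ 2A^{-2}\big)\,\delta_i\le\re^{-\tau_i/2}\delta_i .$$
In particular $\tn{\xi(s_i)}\le2\tn{\xi(s)}$, so Step 3 applies on each interval. This proves the first and third inequalities of (b). The second follows by summing \eqref{e:Mean}, because $\sum_i\tau_i\delta_i\le C\delta_0$. Part (c) follows from \eqref{e:Sob}, since a unit interval is covered by $Cr^{1/40}$ intervals on which $\|v\|_I+\|v'\|_I\le CA$.

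\emph{Step 5. The 2D case.}
If a 3D solution does not depend on $x_2$, its components $(u_1,u_3)$ solve the 2D equation. Extend $u(0)$ by the second component $r(0)\cos x_3$. Give $u'(s)$ the same second component as the extended solution $u(s)$. Now apply the 3D result and erase the second components. This operation is bounded for $\tn\cdot$ by \eqref{e:Norm}, and it commutes with horizontal averaging and with $\re^{t\Delta}$.
\end{proof}

\section{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{t:Over}]
We may assume that $\rho$ is large. We use the parameters
$$A=\rho^{K_0},\qquad R=A^{K_1},\qquad r(0)=R^{K_2},\qquad r(T)=A^{1000},$$
where $K_0,K_1,K_2$ are large constants fixed below. In particular $T\le C\log\rho$, and Theorem \ref{t:Lam} applies if $K_0\ge C_*$.

\emph{Step 1. The large jumps.}
Drive both solutions by the same noise. With probability at least $1/2$, we have $\|Z\|\le1$ up to time $c\rho^{-4}$. By Lemma \ref{l:Loc}(b), both solutions then have $H^5$ norm at most $\rho^C$, with $C$ independent of the $K_i$.

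By (A2), we can write $U=\sum_jc_je_j$. On the next interval, of length $r(0)^{-5}$, consider the following event. Each $L_j$ with $c_j\ne0$ makes exactly one jump within distance $1/\rho$ of $r(0)c_j/b_j$, and apart from these jumps every $L_j$ moves by at most $1/\rho$. Jumps of the prescribed sizes arrive at a rate of at least $r(0)^{-C}$, independently of the rest of the process. So, by \eqref{e:Tail}, this event has probability at least $r(0)^{-C}$.

On this event, Lemma \ref{l:Loc}(a) with $D=Cr(0)$ shows that both solutions end within distance $A$ of $r(0)U$ in $H^5$, if $K_0$ is large. We now reset the clock to $0$ and call the two solutions $u$ and $u'$. It remains to couple their noises $Z$ and $Z'$ so that, with probability at least $1/2$, both survive and coincide on $[T-1,T]$.

\emph{Step 2. The schedule.}
For a large constant $K_3$, put
$$N_m=(m/\log R)^{5/9},\qquad\La_m=(RN_m)^{K_3},\qquad m\ge m_0:=\lceil K_4\log R\rceil .$$
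Given $K_3$, we choose $K_4$ so large that for all $m\ge m_0$,
\begin{equation}\label{e:Sched}
N_m\ge N_0,\qquad C2^{-m}\le\La_m^{-N_m^{5/3}},\qquad\sum_{i\ge m}N_i^{-2}\le CN_m^{-1/5}\log R\le\tfrac12\log R .
\end{equation}
For the second inequality, note that $N_m^{5/3}\log\La_m\le K_3y^{25/27}(1+\log y)\log R$, where $y=m/\log R$.

A \emph{round of index $m$} starting at time $s$ lasts for the time $N_m^{-2}$. Write $N=N_m$ and $\La=\La_m$, and put
$$\xi=u'-u,\qquad u''(s)=u(s)+({\rm Id}-\Pi_N)\xi(s).$$
Thus $u'(s)=u''(s)+\Pi_N\xi(s)$. Suppose that both solutions are alive and that the pair $(u''(s),\Pi_N\xi(s))$ satisfies \eqref{e:CouHyp}. Then we use the coupling of Theorem \ref{t:Cou} for the increments of $(Z,Z')$ on $[s,s+\tau_\La]$. We say that the round \emph{fails} if the conclusion of that theorem does not hold. At all other times, and in all other cases, $Z$ and $Z'$ have the same increments.

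Let $m_1$ be the first index with $N_m>R^{1/200}$, and put $m_2=\lfloor m_1/3\rfloor\ge m_0$. Let $s_0$ be the time at which $r(s_0)=R$. Starting at $s_0$, we perform the rounds $m_0,\dots,m_1-1$ one after another. By \eqref{e:Sched}, they end while $r\ge R^{1/2}$, and hence before $T-3$ if $K_1$ is large. Starting at $T-2$, we perform all the rounds $m\ge m_2$. By \eqref{e:Sched}, they accumulate at a time $t_\infty\le T-1$.

All these times are deterministic, and on each interval both noises have the correct law given the past. So $Z$ and $Z'$ both have the law in \eqref{e:Eq}. The probability that some round fails is at most $2\sum_m\La_m^{-10}\le1/4$. From now on we assume that $Z\in\mathcal T$ and that no round fails. This event has probability at least $1/2$.

\emph{Step 3. The first series of rounds.}
We show that $\tn\xi\le2^{-m}$ at the start of round $m$. For $m=m_0$, Theorem \ref{t:Lam}(b) gives $\tn{\xi(s_0)}\le CA^2R^{-(K_2-1)/2}$. This is at most $2^{-m_0}$ if $K_2=2K_4+3$.

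Suppose that the bound holds at the start $s$ of round $m$, and put $\delta=2^{-m}$. The two noises have had equal increments during a preceding interval of length $N^{-2}/2$, on which Theorem \ref{t:Lam}(c) applies. By Lemma \ref{l:Loc}(c) with $D=CRN^2$, we have $[u(s)]_\La+[u'(s)]_\La\le\La$. This determines $K_3$. With \eqref{e:Norm} and \eqref{e:Sched}, it follows that \eqref{e:CouHyp} holds.

Let $u''$ be the solution started from $u''(s)$ and driven by $Z$. At time $s+\tau_\La$, Theorem \ref{t:Cou} gives $\|u'-u''\|_5\le C\La^{-9}\delta$. Applying Theorem \ref{t:Lam}(b) to $u''-u$, we find
$$\tn{\xi(s+\tau_\La)}\le CA\delta\le1/A,\qquad\|\bar\xi(s+\tau_\La)-\re^{\tau_\La\Delta}({\rm Id}-\Pi_N)\bar\xi(s)\|\le CA^{-2}\delta .$$
The rest of the round has length at least $\frac12R^{-1/100}\ge r^{-1/40}$. We apply Theorem \ref{t:Lam}(b) again, now to $u'-u$ from time $s+\tau_\La$. This gives
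$$\tn{\xi(s+N^{-2})}\le\|\re^{N^{-2}\Delta}({\rm Id}-\Pi_N)\bar\xi(s)\|+CA^{-1}\delta\le(\re^{-1}+CA^{-1})\delta\le\delta/2 .$$
This closes the induction. One more application of Theorem \ref{t:Lam}(b) yields $\tn{\xi(T-2)}\le CA2^{-m_1}$.

\emph{Step 4. The second series of rounds.}
On $[T-3,T]$ we have $r\le CA^{1000}$. By Theorem \ref{t:Lam}(c) and Lemma \ref{l:Loc}(c), we can choose $K_1$ so large that
$$\sup_{[T-2,T]}\|u\|_{10}+\|u'(T-2)\|_{10}+\sup_{[0,T]}\|Z\|\le R^{1/1000}.$$
Since $m_1\ge R^{9/1000}$, interpolation gives $\|\xi\|_5\le\|\xi\|^{1/2}\|\xi\|_{10}^{1/2}\le2^{-m_2}$ at time $T-2$.

We now show that $\|\xi\|_5\le2^{-m}$ at the start of each round $m\ge m_2$. These rounds are so short that the local theory suffices, because $N_m\ge cR^{1/200}$. Condition \eqref{e:CouHyp} is checked as in Step 3; after the first round, the input for Lemma \ref{l:Loc}(c) comes from the $H^5$ bounds. We repeat the argument of Step 3, using Lemma \ref{l:Loc}(a) with $D=CR^{1/1000}$ in place of Theorem \ref{t:Lam}(b). It shows that during round $m$ the norm $\|\xi\|_5$ is multiplied by at most
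$$\re^{-1}+CN_m^{-1}R^{1/1000}+C\La_m^{-9}\le1/2 .$$

Thus $\|\xi\|_5\to0$ along the starting times of the rounds, and $u'$ is bounded in $H^5$ at these times. Almost surely, neither noise jumps at the deterministic time $t_\infty$. By Lemma \ref{l:Loc}(a), $u'$ survives beyond $t_\infty$, and $u'(t_\infty)=u(t_\infty)$. After $t_\infty$ the noises have equal increments, so $u'=u$ up to time $T$.

The total probability of success is at least $r(0)^{-C}/4\ge\rho^{-C}$. We take $T_\rho$ to be $T-1$ plus the time spent in Step 1.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:Main}]
\emph{Step 1. A Lyapunov function.}
Put $V(u)=\|u\|^p$. By Lemma \ref{l:Lya}, $PV\le\re^{-p/4}V+C\rho^{3p}$. Hence
\begin{equation}\label{e:Drift}
P^nV\le\re^{-np/4}V+K,\qquad K=C\rho^{3p}\ge1 .
\end{equation}

\emph{Step 2. Overlap for Leray solutions.}
Let $V(u_0)+V(u_0')\le8K$, and take Leray solutions $u,u'$ that realize $P(u_0,\cdot)$ and $P(u_0',\cdot)$. By Lemma \ref{l:Lya} and Markov's inequality, there is $\tilde\rho=\rho^C\ge\rho$ such that
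$$\int_0^1\PP(\|u(s)\|_1>\tilde\rho)\,\dif s\le\frac1{10},$$
and likewise for $u'$. By Fubini's theorem, there is a deterministic $s\in(0,1)$ with two properties. First, each of $u(s)$ and $u'(s)$ has $H^1$ norm at most $\tilde\rho$ with probability at least $1/2$. Second, \eqref{e:EI} holds from time $s$ almost surely for both solutions.

By weak--strong uniqueness, a Leray solution coincides after such a time with the strong solution, as long as the latter exists. For the same reason, $P\ge Q_1$ on $H^1$. Since the noise after time $s$ is independent of the past,
$$P^n(u_0,\cdot)\ge\E\big[1_{\{\|u(s)\|_1\le\tilde\rho\}}Q_{n-s}(u(s),\cdot)\big],\qquad n\ge1,$$
and likewise for $u_0'$. Choose $n$ with $n-s\in[T_{\tilde\rho},T_{\tilde\rho}+1]$. Apply Theorem \ref{t:Over} with $\tilde\rho$ in place of $\rho$, and average over independent copies of $u(s)$ and $u'(s)$. We find that $P^n(u_0,\cdot)$ and $P^n(u_0',\cdot)$ have overlap at least $\tilde\rho^{-C}/4$.

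The overlap does not decrease with $n$. So there are an integer $n_0\le C\log\rho$ and a number $\e=\rho^{-C}$ such that $P^{n_0}V\le V/4+K$, and the overlap at time $n_0$ is at least $\e$ whenever $V(u_0)+V(u_0')\le8K$.

\emph{Step 3. Contraction.}
We finish with the form of Harris' argument given in \cite{HM11}. Put
$$\beta=\frac\e{4K},\qquad W=V(u_0)+V(u_0'),\qquad{\sf d}(u_0,u_0')=1_{\{u_0\ne u_0'\}}(1+\beta W).$$
Let $u_0\neq u_0'$, and take a maximal coupling of the two laws at time $n_0$. If $W\le8K$, the expected distance is at most $1-\e+\beta(W/4+2K)$. If $W>8K$, it is at most $1+\beta W/2$. In both cases it is at most $(1-\e/3)\,{\sf d}(u_0,u_0')$.

Thus $P^{n_0}$ contracts the total variation distance with weight $\frac12+\beta V$ by the factor $1-\e/3$. The probability measures that integrate $V$ form a complete space for this distance. So $P^{n_0}$ has a unique fixed point $\mu$ in this space. It is invariant for $P$, and $\int V\dif\mu\le K$ by \eqref{e:Drift}. Therefore
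$$\|P^n(u_0,\cdot)-\mu\|_{\rm TV}\le\big(1+\beta V(u_0)+\beta K\big)(1-\e/3)^{\lfloor n/n_0\rfloor}\le C(1+\|u_0\|^p)\exp(-n\rho^{-C}).$$
Since this holds for every $u_0\in H$, there is no other invariant probability measure.
\end{proof}

\end{document}
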